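\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Nonlinear embeddings, $\ell_\infty$ and WCG spaces.]{On nonlinear embeddings between $\ell_\infty$ and weakly compactly generated spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

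\begin{abstract}
We show that $\ell_\infty$ embeds neither coarsely nor uniformly into any Banach space with Corson's property (C). This rules out every weakly compactly generated space, and in particular every $c_0(\Gamma)$. The result holds even for the weaker notions of embeddability studied by Rosendal and Braga. In the other direction, we answer a question of Kalton by showing that every weakly compactly generated space of density at most the continuum Lipschitz embeds into $\ell_\infty$. We also extend Aharoni's embedding theorem to all weakly compactly generated spaces of density less than $\aleph_\omega$, which is the optimal range.
\end{abstract}

\maketitle

\section{Introduction.}\label{SecIntro}

By a theorem of I. Aharoni \cite{A}, every separable metric space Lipschitz embeds into $c_0$. Outside the separable setting, much less is known about which Banach spaces embed into which, even for classical spaces. This paper compares $\ell_\infty$, the spaces $c_0(\Gamma)$, and the weakly compactly generated (WCG) spaces.

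Given a map $f:(M,d)\to(N,\partial)$ between metric spaces and $t\geq0$, put
\begin{align*}
\omega_f(t)&=\sup\{\partial(f(x),f(y))\mid d(x,y)\leq t\},\\
\rho_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)\geq t\},\\
\overline\rho_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)=t\}.
\end{align*}
We call $f$ \emph{coarse} if $\omega_f$ is finite, and a \emph{coarse embedding} if in addition $\rho_f(t)\to\infty$ as $t\to\infty$. A \emph{uniform embedding} is a uniformly continuous map with $\rho_f(t)>0$ for every $t>0$. A \emph{Lipschitz embedding with distortion at most $D$} is a map satisfying $Lt/D\leq\rho_f(t)$ and $\omega_f(t)\leq Lt$, for some $L>0$ and all $t$.

C. Rosendal \cite{Ro} introduced two weaker lower bounds. The map $f$ is \emph{almost uncollapsed} if $\overline\rho_f(t)>0$ for some $t>0$. It is \emph{solvent} if for every $n$ there is $R>0$ so that $\partial(f(x),f(y))>n$ whenever $R\leq d(x,y)\leq R+n$. In particular, $\overline\rho_f$ is unbounded when $f$ is solvent. B. M. Braga \cite{Br} showed that many obstructions to coarse and uniform embeddings, including N. Kalton's Property $\mathcal Q$ \cite{K2}, still apply to such maps. He also proved that a Banach space Lipschitz embeds into $\ell_\infty$ as soon as it admits a coarse solvent map, or a uniformly continuous almost uncollapsed map, into $\ell_\infty$ (\cite{Br}, Theorem 1.7). This leaves the task of locating $\ell_\infty$ among the other nonseparable spaces. Two problems stand out.

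\begin{problem}\label{ProbPelant}
Does $\ell_\infty$ embed coarsely or uniformly into $c_0(\Gamma)$, for some set $\Gamma$?
\end{problem}

\begin{problem}\label{ProbKalton}
Does every reflexive space, or even every WCG space, of density at most $\cc=2^{\aleph_0}$ Lipschitz embed into $\ell_\infty$?
\end{problem}

Problem \ref{ProbPelant} comes from J. Pelant's work on a question of A. H. Stone \cite{St} about point-finite refinements of uniform covers (see \cite{P}, \cite{PHK}, \cite{HS} and \cite{Sw}). Two kinds of obstruction to embeddings into $c_0(\Gamma)$ are known. The first requires large density. For instance, Pelant and V. R\"odl \cite{PR} ruled out $\ell_p(\omega_\omega)$ for $1\leq p<\infty$ (see also \cite{HS}). Since $\ell_\infty$ contains $\ell_1(\cc)$, this settles Problem \ref{ProbPelant} under the extra axiom $\cc>\aleph_\omega$. The second uses interlacing finite subsets of $\omega_1$, and rules out $C[1,\omega_1]$ \cite{PHK}. However, Kalton \cite{K3} showed that the same configurations prevent $C[1,\omega_1]$ from embedding uniformly into $\ell_\infty$.

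Problem \ref{ProbKalton} originates in \cite{K3} (see also \cite{GLZ}). The answer was known to be positive for $c_0(\cc)$ \cite{AL} and for spaces with a long unconditional basis \cite{K3}. Note that a nonseparable WCG space never embeds linearly into $\ell_\infty$.

We solve both problems in ZFC. Section \ref{SecPrelim} contains the background. In Section \ref{SecC}, we prove our main result. A Banach space has \emph{property (C)} if every family of closed convex subsets with empty intersection has a countable subfamily with empty intersection. All WCG spaces have this property.

\begin{thm}\label{ThmMain}
Let $Y$ be a Banach space with property (C). Then every map $f:\ell_\infty\to Y$ satisfies
$$\sup_{t>0}\overline\rho_f(t)\leq 2\inf_{s>0}\omega_f(s).$$
In particular, there is
\begin{enumerate}[(i)]
\item no coarse solvent map $\ell_\infty\to Y$, and
\item no uniformly continuous almost uncollapsed map $\ell_\infty\to Y$.
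\end{enumerate}
Moreover, the unit ball of $\ell_\infty$ does not uniformly embed into $Y$.
\end{thm}

So Problem \ref{ProbPelant} has a negative answer, and no WCG space, however large, is coarsely or uniformly universal for the Banach spaces of density $\cc$. Theorem \ref{ThmMain} also applies to dual spaces. The next corollary should be compared with B. Sari's recent theorem \cite{Sa} that $c_0$ coarsely embeds into a separable dual.

\begin{cor}\label{CorDual}
Let $X$ be a separable Banach space. If there is a coarse solvent map, or a uniformly continuous almost uncollapsed map, $\ell_\infty\to X^*$, then $X$ contains an isomorphic copy of $\ell_1$.
\end{cor}

The case $Y=c_0(\Gamma)$ gives an infinite dimensional version of Lebesgue's covering theorem. A cover of a metric space is \emph{uniform} if, for some $\delta>0$, every open ball of radius $\delta$ lies in one of its members.

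\begin{cor}\label{CorLebesgue}
Let $\mathcal U$ be a uniform cover of $[0,1]^\N$ with the supremum metric. If no member of $\mathcal U$ meets two opposite faces, then some point belongs to infinitely many members of $\mathcal U$.
\end{cor}

A covering statement of this kind was put forward by A. Hohti \cite{Ho}, although Problem \ref{ProbPelant} has continued to be treated as open (see \cite{HS}). We use nothing from \cite{Ho}. Theorem \ref{ThmMain} goes beyond the covering statement, since spaces with property (C) need not embed into any $c_0(\Gamma)$.

The proof of Theorem \ref{ThmMain} uses sums of nested indicator functions, as do the interlacing arguments of \cite{PHK}, \cite{K2} and \cite{K3}. We index them by $\N^\N$, ordered by eventual domination, instead of by $\N$ or $\omega_1$. Eventual domination leaves finitely many coordinates uncontrolled, and the supremum norm sees those coordinates. The main point is to arrange that at most one summand is uncontrolled at each coordinate.

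In Section \ref{SecLinfty}, we answer Problem \ref{ProbKalton}.

\begin{thm}\label{ThmLinfty}
Every subspace $X$ of a WCG space with $\dens X\leq\cc$ Lipschitz embeds into $\ell_\infty$ with distortion at most $3$.
\end{thm}

The density condition is clearly necessary. In contrast with Theorem \ref{ThmMain}, property (C) is not enough here (see Proposition \ref{PropWLD}).

Finally, in Section \ref{Secc0}, we determine how far Aharoni's theorem extends within the class of WCG spaces.

\begin{thm}\label{Thmc0}
Let $d\geq0$ be an integer. Every subspace $X$ of a WCG space with $\dens X\leq\aleph_d$ Lipschitz embeds into $c_0(\omega_d)$ with distortion at most $200(d+1)$.
\end{thm}

As $\ell_2(\omega_\omega)$ does not embed into any $c_0(\Gamma)$ \cite{PR}, it follows that all WCG spaces of density $\kappa$ Lipschitz embed into $c_0(\kappa)$ if and only if $\kappa<\aleph_\omega$. The closest earlier results we know of concern $\ell_1(\omega_d)$ \cite{AKR} and the spaces $L_p(\mu)$ of density less than $\aleph_\omega$ \cite{HJS}.

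\section{Preliminaries.}\label{SecPrelim}

Banach spaces are real, $\N=\{1,2,\ldots\}$, and $[n]=\{1,\ldots,n\}$, with $[0]=\emptyset$. The distance from a point to the empty set is $\infty$.

\subsection{WCG spaces and property (C).}
A Banach space is WCG if it is the closed linear span of a weakly compact set. Reflexive spaces and the spaces $c_0(\Gamma)$ are examples. Property (C) was introduced by H. H. Corson \cite{C}. Since closed convex sets are weakly closed, it holds in every space which is Lindel\"of in its weak topology. WCG spaces are weakly Lindel\"of by a theorem of M. Talagrand \cite{T}. More generally, so is every \emph{weakly Lindel\"of determined} (WLD) space, that is, every space with a linearly dense subset on which each functional has countable support (see \cite{HMVZ}, Chapter 5).

We use weak compactness only through the following standard fact.

\begin{prop}\label{PropAL}
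Let $\kappa$ be an infinite cardinal, and let $X$ be a subspace of a WCG space with $\dens X\leq\kappa$. Then $X$ is a subspace of a Banach space $Z$ which has a linearly dense family $(e_\gamma)_{\gamma\in\Gamma}$ such that $|\Gamma|\leq\kappa$ and
\begin{equation}\label{EqNull}
\{\gamma\in\Gamma\mid |z^*(e_\gamma)|>\eps\}\ \text{ is finite, for all }z^*\in Z^*\text{ and all }\eps>0.
\end{equation}
\end{prop}

\begin{proof}
Let $W\supset X$ be WCG. By the Amir--Lindenstrauss theorem \cite{AmL}, there is an injective weak$^*$-to-weak continuous operator $W^*\to c_0(\Gamma')$, for some set $\Gamma'$. Its coordinates are vectors $e_\gamma\in W$, and they are linearly dense because the operator is injective. Each vector of $W$ lies in the closed span of countably many of them. Hence $X$ lies in the closed span $Z$ of at most $\kappa$ of them.
\end{proof}

\subsection{Eventual domination.}
Let $\cN=\N^\N$. For $g,h\in\cN$ and an integer $N\geq0$, write $h<_Ng$ if $h(n)<g(n)$ for all $n>N$. Write $h<^*g$ if $h<_Ng$ for some $N$. The relation $h\leq g$ is the pointwise order.

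The \emph{diagonal} of a sequence $(h_i)_{i\in\N}$ in $\cN$ is the function $h(n)=\max_{i\leq n}h_i(n)$. It satisfies
\begin{equation}\label{EqDiag}
h<_Ng\ \text{ and }\ i\leq N\quad\text{ imply }\quad h_i<_Ng.
\end{equation}
In particular, $h<^*g$ implies $h_i<^*g$ for all $i$.

\subsection{Set mappings.}
In Section \ref{Secc0} we need one half of K. Kuratowski's characterization of the alephs \cite{Ku}.

\begin{thm}[Kuratowski]\label{ThmKur}
If $|\Gamma|\leq\aleph_d$, there is a map $\theta$ from the $(d+1)$-element subsets of $\Gamma$ to the finite subsets of $\Gamma$ such that every $(d+2)$-element set $W\subset\Gamma$ has an element $\gamma$ with $\gamma\in\theta(W\setminus\{\gamma\})$.
\end{thm}

\section{Maps into spaces with property (C).}\label{SecC}

For $k\in\N$, let $G_k=\{0,1,\ldots,k\}^{\N\times\N}$ with the supremum metric. Theorem \ref{ThmMain} will follow by rescaling the next concentration result.

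\begin{thm}\label{ThmGrid}
Let $Y$ have property (C), and let $k\in\N$ and $\eps>0$. For every map $F:G_k\to Y$ there are $x,y\in G_k$ and $(n,m)\in\N\times\N$ such that $x(n,m)=0$, $y(n,m)=k$, and
$$\|F(x)-F(y)\|\leq2\omega_F(2)+\eps.$$
\end{thm}

Property (C) is used only in the following lemma.

\begin{lemma}\label{LemmaStep}
Let $Y$ have property (C), and let $\delta>0$. Let $\phi:\cN\to Y$ be any map, and let $c$ be a map from $\cN$ into a countable set. Then there are a nonempty set $A\subset\cN$ on which $c$ is constant, a vector $u\in Y$, and $N\in\N$ such that
\begin{equation}\label{EqStep}
\dist\big(u,\conv\{\phi(g)\mid g\in A,\ h<_Ng\}\big)<\delta,\quad\text{ for all }h\in\cN.
\end{equation}
The same then holds with any larger $N$.
\end{lemma}

\begin{proof}
We first show that some fiber $A$ of $c$ contains, for every $h\in\cN$, an element $g$ with $h<^*g$. Otherwise, list the fibers as $(A_i)_i$, with repetitions if necessary, and pick $h_i$ so that no $g\in A_i$ satisfies $h_i<^*g$. If $h$ is the diagonal of $(h_i)_i$, then $h+1$ belongs to no fiber, which is absurd.

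Fix such a fiber $A$. The sets
$$C_h=\overline{\conv}\{\phi(g)\mid g\in A,\ h<^*g\},\qquad h\in\cN,$$
are nonempty, closed and convex. If $h$ is the diagonal of a sequence $(h_i)_i$, then $C_h\subset\bigcap_iC_{h_i}$. So property (C) provides a vector $u\in\bigcap_{h\in\cN}C_h$.

Suppose that, for every $N\in\N$, the inequality in \eqref{EqStep} fails for some function $h_N$. Let $h$ be the diagonal of $(h_N)_N$. As $u\in C_h$, there is a finite set $B\subset\{g\in A\mid h<^*g\}$ with $\dist(u,\conv\phi(B))<\delta$. Since $B$ is finite, there is $N\in\N$ such that $h<_Ng$ for all $g\in B$. By \eqref{EqDiag}, $h_N<_Ng$ for all $g\in B$. This contradicts the choice of $h_N$.

The last assertion holds because increasing $N$ enlarges the set in \eqref{EqStep}.
\end{proof}

We now iterate Lemma \ref{LemmaStep}, starting from the last variable. The map $c$ is used to fix each variable on the initial segment where the later variables cannot be controlled.

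\begin{lemma}\label{LemmaTree}
Let $Y$ have property (C), let $\Phi:\cN^k\to Y$ be any map, and let $\delta>0$. There are $u\in Y$, integers $N_0\geq N_1\geq\ldots\geq N_k=0$, and functions $s_j:[N_j]\to\N$, for $j\in[k]$, with the following property.

For every $h_0\in\cN$ there are $h_1,\ldots,h_k\in\cN$, with $h_0\leq h_1\leq\ldots\leq h_k$, and a nonempty finite set $L\subset\cN^k$ such that
\begin{enumerate}[(i)]
\item $g_j|_{[N_j]}=s_j$, for all $(g_1,\ldots,g_k)\in L$ and all $j\in[k]$,
\item $h_{j-1}<_{N_{j-1}}g_j$ and $g_j\leq h_j$, for all $(g_1,\ldots,g_k)\in L$ and all $j\in[k]$, and
\item $\dist(u,\conv\Phi(L))\leq k\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By backward recursion on $j\in\{0,\ldots,k\}$, we assign to each $t\in\cN^j$ a vector $u_t\in Y$ and a label
$$\lambda_t=(N_j,\ldots,N_k;\,s_{j+1},\ldots,s_k),$$
where $N_j\geq\ldots\geq N_k=0$ and $s_i:[N_i]\to\N$. The entries of the label depend on $t$, but there are only countably many possible labels. For $t\in\cN^k$, let $u_t=\Phi(t)$ and $\lambda_t=(0)$.

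Assume the assignment has been made on $\cN^j$, for some $j\geq1$, and let $t\in\cN^{j-1}$. For $g\in\cN$, let $N(g)$ be the first entry of $\lambda_{(t,g)}$, and put
$$\phi(g)=u_{(t,g)}\quad\text{ and }\quad c(g)=\big(\lambda_{(t,g)},\,g|_{[N(g)]}\big).$$
Lemma \ref{LemmaStep} gives a set $A_t$, a vector $u_t$, and an integer $N_{j-1}$. Write the constant value of $c$ on $A_t$ as $((N_j,\ldots,N_k;s_{j+1},\ldots,s_k),s_j)$. Increasing $N_{j-1}$ if necessary, we may assume that $N_{j-1}\geq N_j$. Set
$$\lambda_t=(N_{j-1},N_j,\ldots,N_k;\,s_j,s_{j+1},\ldots,s_k).$$
This completes the recursion.

Let $u=u_\emptyset$, and from now on let $N_0,\ldots,N_k,s_1,\ldots,s_k$ be the entries of $\lambda_\emptyset$. Call $(g_1,\ldots,g_j)$ \emph{admissible} if $g_i\in A_{(g_1,\ldots,g_{i-1})}$ for all $i\leq j$. By induction on $j$, every admissible sequence of length $j$ has label $(N_j,\ldots,N_k;s_{j+1},\ldots,s_k)$ and satisfies $g_i|_{[N_i]}=s_i$ for all $i\leq j$.

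Given $h_0$, we construct functions $h_j$ and nonempty finite sets $L_j$ of admissible sequences of length $j$. Start with $L_0=\{\emptyset\}$. Suppose $L_{j-1}$ and $h_{j-1}$ have been chosen. For each $t\in L_{j-1}$, \eqref{EqStep} gives a nonempty finite set
$$B_t\subset\{g\in A_t\mid h_{j-1}<_{N_{j-1}}g\}$$
such that $\dist(u_t,\conv\{u_{(t,g)}\mid g\in B_t\})<\delta$. Let
$$L_j=\{(t,g)\mid t\in L_{j-1},\ g\in B_t\},$$
and let $h_j$ be the pointwise maximum of $h_{j-1}$ and of the finitely many functions in $\bigcup_{t\in L_{j-1}}B_t$.

By convexity and induction, $\dist(u,\conv\{u_t\mid t\in L_j\})\leq j\delta$. Hence $L=L_k$ satisfies (i), (ii) and (iii).
\end{proof}

For $\bar g=(g_1,\ldots,g_k)\in\cN^k$, define $x_{\bar g}\in G_k$ by
$$x_{\bar g}(n,m)=\big|\{j\in[k]\mid m\leq g_j(n)\}\big|.$$

\begin{lemma}\label{LemmaDiam}
If $L$ is as in Lemma \ref{LemmaTree}, then $\{x_{\bar g}\mid\bar g\in L\}$ has diameter at most $2$.
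\end{lemma}

\begin{proof}
Fix $(n,m)$. Call $j\in[k]$ \emph{undecided} if the inequality $m\leq g_j(n)$ holds for some, but not all, $\bar g\in L$. It suffices to show that at most two indices are undecided. Each $j$ falls into one of three cases.

If $n\leq N_j$, then $g_j(n)=s_j(n)$ for all $\bar g\in L$. So $j$ is not undecided.

If $n>N_{j-1}$, then $h_{j-1}(n)<g_j(n)\leq h_j(n)$ for all $\bar g\in L$. So $j$ can be undecided only if $h_{j-1}(n)<m\leq h_j(n)$. As $h_0\leq\ldots\leq h_k$, this happens for at most one $j$.

The remaining case is $N_j<n\leq N_{j-1}$. As $N_0\geq\ldots\geq N_k$, this also happens for at most one $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGrid}]
Apply Lemma \ref{LemmaTree} to $\Phi(\bar g)=F(x_{\bar g})$, with $\delta=\eps/(2k)$. Let $h_1,\ldots,h_k$ and $L$ correspond to the constant function $h_0=1$. Then let $h_1',\ldots,h_k'$ and $L'$ correspond to $h_0'=h_k$. Pick $\bar g\in L$ and $\bar g'\in L'$, and put $x=x_{\bar g}$ and $y=x_{\bar g'}$.

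By Lemma \ref{LemmaDiam}, the set $\Phi(L)$ lies in the closed ball of radius $\omega_F(2)$ around $F(x)$. So does its convex hull. Therefore
$$\|F(x)-u\|\leq\omega_F(2)+k\delta.$$
The same argument with $L'$ gives the same bound for $\|F(y)-u\|$. Hence $\|F(x)-F(y)\|\leq2\omega_F(2)+\eps$.

Finally, let $n=N_0+1$ and $m=h_k(n)+1$. For every $j\in[k]$ we have
$$g_j(n)\leq h_k(n)\leq h'_{j-1}(n)<g_j'(n).$$
So $x(n,m)=0$ and $y(n,m)=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $t>0$, and let $f$ be any map from $[0,t]^\N$ into $Y$. Identify $\N$ with $\N\times\N$, and apply Theorem \ref{ThmGrid} to $F(x)=f(tx/k)$. For every $k\in\N$ and $\eps>0$, we obtain points $x,y$ on opposite faces of $[0,t]^\N$ such that
\begin{equation}\label{EqFaces}
\|f(x)-f(y)\|\leq2\omega_f(2t/k)+\eps.
\end{equation}
These points are at distance exactly $t$. Letting $k\to\infty$ and $\eps\to0$, we get
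$$\overline\rho_f(t)\leq2\inf_{s>0}\omega_f(s).$$

Restricting a map on $\ell_\infty$ to the cubes $[0,t]^\N$ now gives the inequality in the theorem. Its right hand side is finite for a coarse map and zero for a uniformly continuous map, which proves (i) and (ii). The case $t=1$ gives the assertion about the unit ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorDual}]
Suppose $X$ does not contain $\ell_1$. By \cite{OR} and \cite{BFT}, every point in the weak$^*$ closure of a subset of $B_{X^{**}}$ is the weak$^*$ limit of a sequence from that subset. By R. Pol's characterization \cite{Po}, a Banach space whose dual ball has this property has property (C). So Theorem \ref{ThmMain} applies to $Y=X^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLebesgue}]
Let $\delta>0$ be as in the definition of a uniform cover, and suppose that every point lies in only finitely many members of $\mathcal U$. Then
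$$f(x)=\Big(\min\big\{\delta,\dist(x,[0,1]^\N\setminus U)\big\}\Big)_{U\in\mathcal U}$$
defines a $1$-Lipschitz map into $c_0(\mathcal U)$. By \eqref{EqFaces}, there are $x,y$ on opposite faces with $\|f(x)-f(y)\|<\delta$. Choose $U\in\mathcal U$ containing the open ball of radius $\delta$ around $x$. Then $f(x)_U=\delta$, so $f(y)_U>0$. Hence $U$ contains both $x$ and $y$, a contradiction.
\end{proof}

\section{Embeddings into $\ell_\infty$.}\label{SecLinfty}

To prove Theorem \ref{ThmLinfty}, we may assume by Proposition \ref{PropAL} that $X$ has a linearly dense family $(e_\gamma)_{\gamma\in\Gamma}$ satisfying \eqref{EqNull}, with $\emptyset\neq\Gamma\subset\R$. We will sort pairs of vectors into countably many classes by locating their supports in rational intervals. This use of the real line is in the spirit of \cite{AL} and \cite{K3}. Since no unconditionality is available, we also require the intervals to isolate the supports from the large coordinates of suitable norming functionals.

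A \emph{pattern} $\tau$ consists of
\begin{itemize}
\item a number $n\in\N$ and pairwise disjoint open intervals $I_1,\ldots,I_n$ with rational endpoints, and
\item rational numbers $\eps>0$, $r$, $(p_i)_{i\in[n]}$, $(q_i)_{i\in[n]}$ and $(r_J)_{J\subset[n]}$.
\end{itemize}
There are countably many patterns. Given $\tau$, a tuple $\bar\gamma\in\prod_{i\in[n]}(I_i\cap\Gamma)$, and $J\subset[n]$, write
$$x_{\bar\gamma}=\sum_{i\in[n]}p_ie_{\gamma_i},\qquad y^J_{\bar\gamma}=\sum_{i\in J}q_ie_{\gamma_i},\qquad y_{\bar\gamma}=y_{\bar\gamma}^{[n]}.$$
We say that $\bar\gamma$ \emph{fits} $\tau$ if
\begin{enumerate}[(a)]
\item $\|x_{\bar\gamma}-y_{\bar\gamma}\|\geq r$,
\item $r_J\leq\|y^J_{\bar\gamma}\|\leq r_J+\eps$, for all $J\subset[n]$, and
\item for each $J\subset[n]$ there is $x_J^*\in B_{X^*}$ such that $x_J^*(x_{\bar\gamma}-y^J_{\bar\gamma})=\|x_{\bar\gamma}-y^J_{\bar\gamma}\|$ and
$$|q_ix_J^*(e_\beta)|\leq\eps/n,\quad\text{ for all }i\in[n]\text{ and all }\beta\in(I_i\cap\Gamma)\setminus\{\gamma_i\}.$$
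\end{enumerate}

\begin{lemma}\label{LemmaPattern}
If $\bar\gamma$ and $\bar\beta$ both fit $\tau$, then $\|x_{\bar\gamma}-y_{\bar\beta}\|\geq r/3-\eps$.
\end{lemma}

\begin{proof}
Let $D=\|x_{\bar\gamma}-y_{\bar\beta}\|$, $J=\{i\mid\gamma_i=\beta_i\}$, $K=[n]\setminus J$, and $z=x_{\bar\gamma}-y^J_{\bar\gamma}$. Then
$$x_{\bar\gamma}-y_{\bar\beta}=z-y^K_{\bar\beta}\quad\text{ and }\quad x_{\bar\gamma}-y_{\bar\gamma}=z-y^K_{\bar\gamma}.$$
Let $x_J^*$ be given by (c) for $\bar\gamma$. Since $\beta_i\neq\gamma_i$ for $i\in K$, we have $|x_J^*(y^K_{\bar\beta})|\leq\eps$. Applying $x_J^*$ to the first identity gives $\|z\|\leq D+\eps$.

It follows that $\|y^K_{\bar\beta}\|\leq\|z\|+D\leq2D+\eps$. By (b), applied to both tuples, $\|y^K_{\bar\gamma}\|\leq2D+2\eps$. Finally, (a) and the second identity give
$$r\leq\|z\|+\|y^K_{\bar\gamma}\|\leq3D+3\eps.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLinfty}]
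Let $\mathcal T$ be the countable set of patterns which are fitted by some tuple. For $\tau\in\mathcal T$, let $A_\tau=\{x_{\bar\gamma}\mid\bar\gamma\text{ fits }\tau\}$. The formula
$$F(x)=\big(\dist(x,A_\tau)-\dist(0,A_\tau)\big)_{\tau\in\mathcal T}$$
defines a $1$-Lipschitz map $X\to\ell_\infty(\mathcal T)$. We show that $\|F(x)-F(y)\|\geq\|x-y\|/3$. By density, we may assume that
$$x=\sum_{i\in[n]}p_ie_{\gamma_i}\quad\text{ and }\quad y=\sum_{i\in[n]}q_ie_{\gamma_i},$$
where the $\gamma_i$ are distinct and the coefficients are rational, possibly zero.

Fix a rational $\eps>0$. Choose a rational $r$ with $\|x-y\|-\eps\leq r\leq\|x-y\|$, and rationals $r_J$ satisfying (b). For each $J$, choose $x_J^*\in B_{X^*}$ norming $x-\sum_{i\in J}q_ie_{\gamma_i}$. By \eqref{EqNull}, the set
$$E=\{\beta\in\Gamma\mid |q_ix_J^*(e_\beta)|>\eps/n\text{ for some }i\text{ and }J\}$$
is finite. So there are pairwise disjoint open intervals $I_i\ni\gamma_i$, with rational endpoints, such that $I_i\cap E\subset\{\gamma_i\}$.

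These data form a pattern $\tau$ which $\bar\gamma$ fits. Thus $x\in A_\tau$, while Lemma \ref{LemmaPattern} gives $\dist(y,A_\tau)\geq r/3-\eps$. Therefore
$$\|F(x)-F(y)\|\geq\frac{\|x-y\|-\eps}{3}-\eps.$$
As $\eps$ was arbitrary, the proof is complete.
\end{proof}

Theorem \ref{ThmLinfty} does not extend to all spaces with property (C). Our example is built on a tree which is a familiar source of counterexamples in this area. Its proof passes through a forcing extension, but the statement is a theorem of ZFC.

\begin{prop}\label{PropWLD}
There is a WLD space $X$ with $\dens X\leq\cc$ which admits no coarse solvent map, and no uniformly continuous almost uncollapsed map, into $\ell_\infty$.
\end{prop}

\begin{proof}
Fix a stationary set $S\subset\omega_1$ whose complement is stationary. Let $T$ be the set of nonempty countable subsets of $S$ which are closed in $\omega_1$, ordered by end extension. Then $T$ is a tree and $|T|\leq\cc$. It has no uncountable chain, because the union of such a chain would be a closed unbounded subset of $S$. Let $X$ be the completion of $c_{00}(T)$ under the norm
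$$\Big\|\sum_ta_te_t\Big\|=\sup_{s\in T}\Big|\sum_{t\leq s}a_t\Big|.$$

Along an antichain, $(e_t)$ is isometrically equivalent to the unit vector basis of $c_0$. So, for $x^*\in X^*$ and $\eps>0$, the set $\{t\mid|x^*(e_t)|>\eps\}$ contains no infinite antichain. Every uncountable partial order contains an infinite antichain or an uncountable chain \cite{DM}. Hence this set is countable, and $X$ is WLD.

Suppose that $X$ admits a map as in the statement. By \cite{Br}, Theorem 1.7, there is a Lipschitz embedding $f:X\to\ell_\infty$. By \cite{BHK}, forcing with $T$ adds no reals, preserves $\omega_1$, and adds a strictly increasing chain $(t_\alpha)_{\alpha<\omega_1}$ in $T$. In the extension, the restriction of $f$ to the rational span of $(e_t)_{t\in T}$ is still a Lipschitz embedding into $\ell_\infty$. For $\alpha_1<\ldots<\alpha_n$,
$$\Big\|\sum_{i=1}^na_ie_{t_{\alpha_i}}\Big\|=\max_{j\leq n}\Big|\sum_{i=1}^ja_i\Big|=\Big\|\sum_{i=1}^na_i\mathbf 1_{(\alpha_i,\omega_1]}\Big\|_\infty.$$
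The rational span of the functions $\mathbf 1_{(\alpha,\omega_1]}$ is dense in $C[1,\omega_1]$. So, in the extension, $C[1,\omega_1]$ Lipschitz embeds into $\ell_\infty$. This contradicts Kalton's theorem \cite{K3}, which is proved in ZFC.
\end{proof}

\section{Embeddings into $c_0(\Gamma)$.}\label{Secc0}

Theorem \ref{Thmc0} rests on the following rounding lemma. A vector will be rounded by restricting it to the intersection of a family of subsets of its support. Theorem \ref{ThmKur} shows that $d+1$ of those subsets already give the whole intersection, and this bounds the error.

\begin{lemma}\label{LemmaRound}
Let $X$ be a Banach space with a linearly dense family $(e_\gamma)_{\gamma\in\Gamma}$ satisfying \eqref{EqNull}, where $|\Gamma|\leq\aleph_d$. There is a map $c$ from $X$ into the rational span of $(e_\gamma)_{\gamma\in\Gamma}$ such that
\begin{enumerate}[(i)]
\item $\|c(y)-y\|<10d+11$, for all $y\in X$, and
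\item $c$ takes only finitely many values on each open ball of radius $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Q$ as an increasing union of finite sets $Q_m$ with $0\in Q_m\subset[-m,m]$. Let $K_m$ be the set of functions $a:\Gamma\to Q_m$ with $|\supp a|\leq m$. For $a\in K_m$ and $E\subset\Gamma$, write
$$a_E=\sum_{\gamma\in E}a(\gamma)e_\gamma\quad\text{ and }\quad\hat a=a_\Gamma.$$
Write $b\sqsubseteq a$ if $b=a\mathbf 1_E$ for some $E$. For $x\in X$, let
$$K_m(x)=\{a\in K_m\mid\|\hat a-x\|\leq2\}.$$
The number $m$ is fixed until the last paragraph of the proof.

\medskip
\noindent\textbf{Claim 1.} Each $K_m(x)$ has only finitely many $\sqsubseteq$-minimal elements.
\medskip

Suppose $(a^i)_i$ is a sequence of distinct minimal elements. The supports have bounded size and $Q_m$ is finite. So, by the $\Delta$-system lemma, we may assume that $a^i=b+w^i$, where $b\sqsubseteq a^i$ and the $w^i\in K_m$ have pairwise disjoint supports. By \eqref{EqNull}, the vectors $\widehat{w^i}$ tend weakly to zero. Hence $b\in K_m(x)$, and minimality gives $a^i=b$ for all $i$. This contradiction proves Claim 1.

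For each $b\in K_m$, fix $b^*\in B_{X^*}$ with $b^*(\hat b)=\|\hat b\|$. The set
$$E(b)=\{\gamma\in\Gamma\mid|b^*(e_\gamma)|>m^{-2}\}$$
is finite. Let $\theta$ be given by Theorem \ref{ThmKur}. For finite $W\subset\Gamma$, put
$$\Psi(W)=W\cup\bigcup_{\substack{W'\subset W\\|W'|=d+1}}\theta(W')\cup\bigcup_{\substack{b\in K_m\\ \supp b\subset W}}E(b).$$
Each $\Psi(W)$ is finite, and $\Psi$ preserves inclusions.

Let $a\in K_m$ and $S=\supp a$. Call $R\subset S$ \emph{closed} if $\Psi(R)\cap S=R$. The set $S$ is closed, and so is any intersection of closed sets. We have
\begin{equation}\label{EqProj}
\|a_{E\cap R}\|\leq\|a_E\|+1,\quad\text{ for all }E\subset S\text{ and all closed }R.
\end{equation}
Indeed, let $b=a\mathbf 1_{E\cap R}$. As $R$ is closed, $E(b)\cap S\subset R$. So $|b^*(a_{E\setminus R})|\leq m\cdot m\cdot m^{-2}=1$, and therefore $\|\hat b\|=b^*(a_E)-b^*(a_{E\setminus R})\leq\|a_E\|+1$.

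Call a closed set $R$ \emph{large} if $\|a_{S\setminus R}\|\leq9$. Let $R(a)$ be the intersection of all large sets, and put $\pi_m(a)=a_{R(a)}$.

\medskip
\noindent\textbf{Claim 2.} $\|\hat a-\pi_m(a)\|\leq10(d+1)$.
\medskip

Write $R(a)=R_1\cap\ldots\cap R_n$, where the $R_i$ are large and $n\geq1$ is as small as possible. Suppose $n\geq d+2$. By minimality, for each $i$ there is $\gamma_i\notin R_i$ which belongs to $R_j$ for all $j\neq i$. These points of $S$ are distinct. Let $W=\{\gamma_1,\ldots,\gamma_{d+2}\}$. For some $i\leq d+2$ we have $\gamma_i\in\theta(W\setminus\{\gamma_i\})$. But $W\setminus\{\gamma_i\}\subset R_i$, so $\gamma_i\in\Psi(R_i)\cap S=R_i$, which is false. Hence $n\leq d+1$.

Now $S\setminus R(a)$ is the disjoint union of the sets
$$E_i=(S\setminus R_i)\cap R_1\cap\ldots\cap R_{i-1},\qquad i\in[n].$$
By \eqref{EqProj}, $\|a_{E_i}\|\leq10$ for each $i$. This proves Claim 2.

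\medskip
\noindent\textbf{Claim 3.} For every $x\in X$, the set $\pi_m(K_m(x))$ is finite.
\medskip

Let $a\in K_m(x)$ and $S=\supp a$. Choose a minimal element $b\sqsubseteq a$ of $K_m(x)$, and let $B=\supp b$. Then $\|a_{S\setminus B}\|=\|\hat a-\hat b\|\leq4$. Starting from $B$, iterate the operation $W\mapsto\Psi(W)\cap S$. As $|S|\leq m$, after at most $m$ steps we reach a closed set $R$, and $B\subset R\subset\Psi^m(B)$, where $\Psi^m$ is the $m$-th iterate of $\Psi$. By \eqref{EqProj},
$$\|a_{S\setminus R}\|\leq\|a_{S\setminus B}\|+\|a_{(S\setminus B)\cap R}\|\leq4+5=9.$$
So $R$ is large, and $R(a)\subset\Psi^m(B)$. By Claim 1, there are only finitely many possibilities for $B$. Thus all the sets $R(a)$, for $a\in K_m(x)$, lie in a single finite set. Since $Q_m$ is finite, Claim 3 follows.

For $y\in X$, let $m(y)$ be the least $m$ for which some $a\in K_m$ satisfies $\|\hat a-y\|<1$. Choose such an element $a^y\in K_{m(y)}$, and put $c(y)=\pi_{m(y)}(a^y)$. Claim 2 gives (i). To check (ii), fix $x\in X$, and choose $m_0$ and $a\in K_{m_0}$ with $\|\hat a-x\|<1/2$. If $\|y-x\|<1/2$, then $m(y)\leq m_0$ and $a^y\in K_{m(y)}(x)$. So $c(y)$ belongs to $\bigcup_{m\leq m_0}\pi_m(K_m(x))$, which is finite by Claim 3.
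\end{proof}

The passage from such a map to an embedding is standard (see \cite{A}, \cite{P} and \cite{Sw}). We include the short argument.

\begin{proof}[Proof of Theorem \ref{Thmc0}]
By Proposition \ref{PropAL}, we may assume that $X$ is as in Lemma \ref{LemmaRound}. Let $c$ be the map given there, let $\Delta=10d+11$, and let
$$V=\{v\in c(X)\mid\|v\|\geq\Delta+1\}.$$
Then $|V|\leq\aleph_d$. For $v\in V$, consider the $1$-Lipschitz function
$$\varphi_v(x)=\max\big\{0,\tfrac12-\dist(x,c^{-1}(v))\big\}.$$
If $\varphi_v(x)>0$, then $v=c(y)$ for some $y$ with $\|y-x\|<1/2$. For a given $x$ there are only finitely many such $v$, and each satisfies $\|x-v\|<\Delta+1/2$. In particular, all the $\varphi_v$ vanish on $\frac12B_X$. Define
$$F(x)=\big(2^j\varphi_v(2^{-j}x)\big)_{(j,v)\in\Z\times V}.$$
For fixed $x$, the $j$-th row is finitely supported, is bounded by $2^{j-1}$, and vanishes for all large $j$. So $F$ is a $1$-Lipschitz map into $c_0(\Z\times V)$.

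Suppose $\|x-y\|\geq4\Delta+2$. One of the two vectors, say $x$, has norm at least $2\Delta+1$. Then $v=c(x)$ belongs to $V$, $\varphi_v(x)=1/2$, and $\varphi_v(y)=0$.

For arbitrary $x\neq y$, choose $j\in\Z$ with $4\Delta+2\leq2^{-j}\|x-y\|<8\Delta+4$. Applying the previous paragraph to $2^{-j}x$ and $2^{-j}y$, we obtain
$$\|F(x)-F(y)\|\geq2^{j-1}>\frac{\|x-y\|}{16\Delta+8}.$$
Since $16\Delta+8=160d+184\leq200(d+1)$, the theorem follows.
\end{proof}

\section{Open questions.}

A space containing $\ell_\infty$ coarsely and uniformly need not contain it linearly. Indeed, every Banach space embeds in this way into a space with the Schur property \cite{K1}. Such spaces contain $\ell_1$, which suggests the following strengthening of Theorem \ref{ThmMain} for one class of targets.

\begin{problem}
Suppose $\ell_\infty$ embeds coarsely or uniformly into a Banach space $Y$. Must $Y$ contain $\ell_1$? Can $Y$ be an Asplund space?
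\end{problem}

Theorem \ref{ThmLinfty} and Proposition \ref{PropWLD} show that the dividing line for embeddability into $\ell_\infty$ passes through the class of WLD spaces.

\begin{problem}
Is there a linear characterization of the WLD spaces which Lipschitz embed into $\ell_\infty$?
\end{problem}

We have not determined the best constants in our embedding theorems.

\begin{problem}
Does every WCG space of density at most $\cc$ embed isometrically into $\ell_\infty$? Is linear growth in $d$ necessary in Theorem \ref{Thmc0}?
\end{problem}

\begin{thebibliography}{HMVZ}

\bibitem[A]{A}
I. Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. 19 (1974), 284--291.

\bibitem[AL]{AL}
I. Aharoni and J. Lindenstrauss, \emph{Uniform equivalence between Banach spaces}, Bull. Amer. Math. Soc. 84 (1978), 281--283.

\bibitem[AmL]{AmL}
D. Amir and J. Lindenstrauss, \emph{The structure of weakly compact sets in Banach spaces}, Ann. of Math. 88 (1968), 35--46.

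\bibitem[AKR]{AKR}
C. Avart, P. Komj\'ath and V. R\"odl, \emph{Note on the point character of $\ell_1$-spaces}, Israel J. Math. (2012).

\bibitem[BHK]{BHK}
J. E. Baumgartner, L. A. Harrington and E. M. Kleinberg, \emph{Adding a closed unbounded set}, J. Symbolic Logic 41 (1976), 481--482.

\bibitem[BFT]{BFT}
J. Bourgain, D. H. Fremlin and M. Talagrand, \emph{Pointwise compact sets of Baire-measurable functions}, Amer. J. Math. 100 (1978), 845--886.

\bibitem[Br]{Br}
B. M. Braga, \emph{On weaker notions of nonlinear embeddings between Banach spaces}, J. Funct. Anal. 274 (2018); arXiv:1607.06127.

\bibitem[C]{C}
H. H. Corson, \emph{The weak topology of a Banach space}, Trans. Amer. Math. Soc. 101 (1961), 1--15.

\bibitem[DM]{DM}
B. Dushnik and E. W. Miller, \emph{Partially ordered sets}, Amer. J. Math. 63 (1941), 600--610.

\bibitem[GLZ]{GLZ}
G. Godefroy, G. Lancien and V. Zizler, \emph{The non-linear geometry of Banach spaces after Nigel Kalton}, Rocky Mountain J. Math. 44 (2014), 1529--1583.

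\bibitem[HJS]{HJS}
P. H\'ajek, M. Johanis and Th. Schlumprecht, \emph{Remarks on the point character of Banach spaces and non-linear embeddings into $c_0(\Gamma)$}, preprint, 2024.

\bibitem[HMVZ]{HMVZ}
P. H\'ajek, V. Montesinos Santaluc\'ia, J. Vanderwerff and V. Zizler, \emph{Biorthogonal Systems in Banach Spaces}, CMS Books in Mathematics, Springer, New York, 2008.

\bibitem[HS]{HS}
P. H\'ajek and Th. Schlumprecht, \emph{On coarse embeddings into $c_0(\Gamma)$}, Quart. J. Math. 69 (2018), 211--222.

\bibitem[Ho]{Ho}
A. Hohti, \emph{An infinitary version of Sperner's Lemma}, Comment. Math. Univ. Carolin. 47 (2006), 503--514.

\bibitem[K1]{K1}
N. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004), 171--217.

\bibitem[K2]{K2}
N. Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Quart. J. Math. 58 (2007), 393--414.

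\bibitem[K3]{K3}
N. Kalton, \emph{Lipschitz and uniform embeddings into $\ell_\infty$}, Fund. Math. 212 (2011), 53--69.

\bibitem[Ku]{Ku}
K. Kuratowski, \emph{Sur une caract\'erisation des alephs}, Fund. Math. 38 (1951), 14--17.

\bibitem[OR]{OR}
E. Odell and H. P. Rosenthal, \emph{A double-dual characterization of separable Banach spaces containing $\ell^1$}, Israel J. Math. 20 (1975), 375--384.

\bibitem[P]{P}
J. Pelant, \emph{Embeddings into $c_0$}, Topology Appl. 57 (1994), 259--269.

\bibitem[PHK]{PHK}
J. Pelant, P. Holick\'y and O. F. K. Kalenda, \emph{$C(K)$ spaces which cannot be uniformly embedded into $c_0(\Gamma)$}, Fund. Math. 192 (2006), 245--254.

\bibitem[PR]{PR}
J. Pelant and V. R\"odl, \emph{On coverings of infinite-dimensional metric spaces}, Discrete Math. 108 (1992), 75--81.

\bibitem[Po]{Po}
R. Pol, \emph{On a question of H. H. Corson and some related problems}, Fund. Math. 109 (1980), 143--154.

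\bibitem[Ro]{Ro}
C. Rosendal, \emph{Equivariant geometry of Banach spaces and topological groups}, Forum Math. Sigma 5 (2017), e22.

\bibitem[Sa]{Sa}
B. Sari, \emph{A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space}, arXiv:2608.04117.

\bibitem[St]{St}
A. H. Stone, \emph{Universal spaces for some metrizable uniformities}, Quart. J. Math. 11 (1960), 105--115.

\bibitem[Sw]{Sw}
A. Swift, \emph{On coarse Lipschitz embeddability into $c_0(\kappa)$}, Fund. Math. 241 (2018), 67--81.

\bibitem[T]{T}
M. Talagrand, \emph{Sur une conjecture de H. H. Corson}, Bull. Sci. Math. 99 (1975), 211--212.

\end{thebibliography}
\end{document}
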